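\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proofclaim}{\begin{proof}[Proof of Claim]}{\end{proof}}

\newcommand{\dic}{\vec{\chi}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tow}{tow}

\title{The Erd\H{o}s--Neumann-Lara conjecture\\ up to a factor $2^{\log^*\Delta}$}
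\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Erd\H{o}s and Neumann-Lara conjectured in 1979 that every graph of large chromatic number has an orientation of large dichromatic number. We prove that every graph with chromatic number $\chi$ and maximum degree $\Delta$ has an orientation with dichromatic number $\Omega\bigl(\chi/(2^{\log^*\Delta}\log\chi)\bigr)$, where $\log^*$ is the iterated logarithm. If $\Delta$ is bounded by a tower of fixed height in $\chi$, we get the optimal order $\chi/\log\chi$. The same bounds hold for the chromatic number of a random subgraph, which answers a question of Bukh up to the same factor. The conjecture remains open in full generality, but the maximum degree of a counterexample must be at least a tower of height $(1-o(1))\log_2\chi$. The main new tool is that taking pairwise intersections makes a spread family of sets exponentially more spread.
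\end{abstract}

\noindent\emph{In this paper, we bound the dichromatic number of a random orientation from below in terms of the chromatic number of the underlying graph.}

\section{Introduction}

\subsection{From chromatic number to dichromatic number}

A \emph{$k$-dicolouring} of a digraph $D$ is an assignment of $k$ colours to its vertices with no monochromatic directed cycle. The \emph{dichromatic number} $\dic(D)$ is the least $k$ for which there is one~\cite{NL82}. A large part of the theory, presented in Aubian's thesis~\cite{A23}, asks which features of a digraph force $\dic(D)$ to be large. The most basic candidate is the chromatic number of the underlying graph, and this is the subject of one of the oldest problems in the area.

\begin{conjecture}[Erd\H{o}s, Neumann-Lara, 1979, \cite{E79}]\label{conj:ENL}
For every integer $k$, every graph of sufficiently large chromatic number has an orientation with dichromatic number at least $k$.
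\end{conjecture}

The conjecture is open already for $k=3$. Since tournaments on $n$ vertices have dichromatic number $O(n/\log n)$, the best lower bound one can hope for has order $\chi(G)/\log\chi(G)$.

A union bound shows that a random orientation of $G$ is likely to have dichromatic number $\Omega(\chi(G)/\log|V(G)|)$. This says nothing once $G$ has $2^{\chi(G)}$ vertices. The main progress is due to Mohar and Wu~\cite{MW16}, who obtained the bound $\Omega(\chi_f(G)/\log\chi_f(G))$, where $\chi_f$ is the fractional chromatic number. This leaves the graphs with bounded fractional chromatic number. Some of them have been treated using their particular structure, notably Kneser graphs~\cite{MW16}.

\subsection{Our results}

Set $\tow_0(x)=x$ and $\tow_{h+1}(x)=2^{\tow_h(x)}$, and let $\log^*x$ be the least $h\geq 0$ with $\tow_h(1)\geq x$. We write $\log$ for the logarithm in base $2$, and $\Delta(G)$ for the maximum degree of $G$.

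\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $G$ be a graph with chromatic number $\chi\geq2$, and let $h\geq0$ be an integer such that $\Delta(G)\leq\tow_h(\chi)$. Then, with probability at least $1-\chi^{-4}$, a uniformly random orientation $D$ of $G$ satisfies
\[
\dic(D)\geq \frac{c}{2^h}\cdot\frac{\chi}{\log\chi}.
\]
\end{theorem}

For each fixed $h$, this is Conjecture~\ref{conj:ENL} with the optimal order of magnitude. It applies for instance to the iterated line graphs of transitive tournaments (or shift graphs) used in~\cite{A23}. After $h\geq1$ iterations, these satisfy $\Delta\leq\tow_h(\chi)$ and have fractional chromatic number at most $4$. As the choice $h=\log^*\Delta(G)$ is always allowed, we also get a bound for all graphs.

\begin{corollary}\label{cor:main}
Every graph $G$ with at least one edge has an orientation $D$ such that
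\[
\dic(D)\geq \frac{c\,\chi(G)}{2^{\log^*\Delta(G)}\log\chi(G)}.
\]
\end{corollary}

We do not prove Conjecture~\ref{conj:ENL} in full, since a dependence on $\Delta(G)$ remains. However, if all orientations of $G$ are $k$-dicolourable, then $\Delta(G)$ must be at least a tower of twos of height $\log\chi(G)-\log\log\chi(G)-\log k-O(1)$.

\medskip

The proof also applies to an undirected relative of the conjecture. Let $G_p$ be obtained from $G$ by keeping each edge independently with probability $p$. Bukh asked whether $\EE\,\chi(G_{1/2})=\Omega(\chi(G)/\log\chi(G))$, see~\cite{BKN25}. Alon, Krivelevich and Sudakov~\cite{AKS97} proved a bound of order $\chi(G)/\log|V(G)|$, and Mohar and Wu~\cite{MW20} proved the fractional version.

\begin{theorem}\label{thm:subgraph}
There is an absolute constant $c>0$ with the following property. Let $G$, $\chi$ and $h$ be as in Theorem~\ref{thm:main}, and let $0<p\leq1$. Then, with probability at least $1-\chi^{-4}$,
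\[
\chi(G_p)\geq \frac{c\,p}{2^h}\cdot\frac{\chi}{\log\chi}.
\]
\end{theorem}

Both theorems go through a notion that lies between fractional and ordinary colouring.

\begin{definition}[Spread]
A random subset $Z$ of a finite set $V$ is \emph{$\eps$-spread} if $\PP(T\subseteq Z)\leq\eps^{|T|}$ for every $T\subseteq V$. A family $\mc F$ of subsets of $V$ is \emph{$\eps$-spread} if some $\eps$-spread random set takes all its values in $\mc F$.
\end{definition}

We look for random partial colourings of $G$ whose set of uncoloured vertices is spread. A fractional colouring only provides this inequality for $|T|=1$. The benefit of having it for all $T$ is the following theorem, in which $\mc F\wedge\mc F=\{Z\cap Z'\mid Z,Z'\in\mc F\}$.

\begin{theorem}\label{thm:amplify}
Let $0<\eps<1$. If $\mc F$ is $\eps$-spread, then $\mc F\wedge\mc F$ is $2\exp\bigl(-\frac{1}{24\sqrt\eps}\bigr)$-spread.
\end{theorem}

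Intersecting two independent samples would only give $\eps^2$. By the work of Alweiss, Lovett, Wu and Zhang~\cite{ALWZ21} and of Frankston, Kahn, Narayanan and Park~\cite{FKNP21}, $\mc F$ has two disjoint members when $1/\eps$ is a large multiple of $\log|V|$. Theorem~\ref{thm:amplify} is a counterpart of this fact that does not involve $|V|$. The closest result we know is Pham's sharp selector theorem~\cite{P25}. It gives an exponential gain for one weight function on each member of $\mc F$, whereas we need to control all sets $T$ at once.

\medskip

Section~\ref{sec:tools} gathers the tools. In Section~\ref{sec:spread}, we show that if a random orientation of $G$ has a reasonable chance of being $k$-dicolourable, then $O(k\log\chi)$ colours suffice to colour $G$ outside a spread set. In Section~\ref{sec:amplify} we prove Theorem~\ref{thm:amplify}, so that each doubling of the number of colours improves the spread by one exponential. In Section~\ref{sec:end}, we colour the whole graph once $\eps$ is below $(\Delta+1)^{-2}$. Section~\ref{sec:perspectives} discusses the limits of the method.

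\section{Definitions and tools}\label{sec:tools}

Graphs are finite and simple. Throughout, $G$ is a graph with non-empty vertex set $V$. For a real $K\geq0$, we set
\[
\mc Z_K=\{Z\subseteq V\mid \chi(G\setminus Z)\leq K\}.
\]
Using two disjoint sets of colours, we see that
\begin{equation}\label{eq:double}
\mc Z_K\wedge\mc Z_K\subseteq\mc Z_{2K}.
\end{equation}
For $x\in\RR^V$ and $T\subseteq V$, we write $x(T)=\sum_{v\in T}x_v$. Given any map $\varphi:V\to[k]$, we denote by $G_\varphi$ the spanning subgraph of $G$ formed by the monochromatic edges, and by $e_\varphi(X)$ the number of edges of $G_\varphi$ with both ends in $X$.

The next definition contains all we use about random orientations and random subgraphs.

\begin{definition}[Sparse]
A random set $\Phi$ of maps $V\to[k]$ is \emph{$p$-sparse} if, for every $X\subseteq V$ and every real $m\geq0$,
\[
\PP\bigl(e_\varphi(X)\geq m\text{ for some }\varphi\in\Phi\bigr)\leq(3k)^{|X|}\,2^{-pm}.
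\]
\end{definition}

\begin{lemma}\label{lem:count}
The set of $k$-dicolourings of a uniformly random orientation of $G$ is $\frac12$-sparse. The set of proper $k$-colourings of $G_p$ is $p$-sparse.
\end{lemma}

\begin{proof}
There are $k^{|X|}$ maps $X\to[k]$. Fix one whose monochromatic edges form a graph $H$ on $X$ with $m'\geq m$ edges.

We count acyclic orientations as in~\cite{MW16}. An acyclic orientation of $H$ can be recovered from its out-degrees by removing sinks one at a time. Since $d+1\leq3\cdot2^{d/4}$ for all $d\geq0$, the number of such orientations is at most
\[
\prod_{v\in X}(d_H(v)+1)\leq3^{|X|}\,2^{m'/2}.
\]
Hence our map extends to a dicolouring with probability at most $3^{|X|}2^{-m/2}$. It extends to a proper colouring of $G_p$ with probability at most $(1-p)^{m'}\leq2^{-pm}$. A union bound gives both statements.
\end{proof}

Let $\xi=(\xi_v)_{v\in V}$ have independent coordinates with density $\frac12e^{-|s|}$ on $\RR$. Note that $\EE\,e^{\xi_v/2}=\frac43$. The \emph{width} of a non-empty bounded set $S\subseteq\RR^V$ is
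\[
w(S)=\EE\sup_{x\in S}\langle x,\xi\rangle.
\]
We need one part of Talagrand's majorizing measure theorem for exponential variables. It is usually written $\gamma_1(S,d_\infty)\leq L\,w(S)$.

\begin{theorem}[Talagrand, \cite{T94}, see also \cite{T21}]\label{thm:talagrand}
There is an absolute constant $L$ with the following property. Every non-empty bounded set $S\subseteq\RR^V$ has non-empty subsets $S_0,S_1,\dots$ with $|S_j|\leq2^{2^j}$ such that, for every $x\in S$,
\[
\sum_{j\geq0}2^j\min_{y\in S_j}\|x-y\|_\infty\leq L\,w(S).
\]
\end{theorem}

We also use the minimax theorem for finite games and the two classical results below. A function $f:\RR^a\to[0,\infty)$ is \emph{log-concave} if $\ln f$ is concave, where $\ln0=-\infty$.

\begin{theorem}[Pr\'ekopa, \cite{P73}]\label{thm:prekopa}
If $f(x,y)$ is log-concave on $\RR^a\times\RR^b$ and integrable in $y$ for every $x$, then $x\mapsto\int f(x,y)\,dy$ is log-concave.
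\end{theorem}

\begin{theorem}[Knaster, Kuratowski, Mazurkiewicz, \cite{KKM29}]\label{thm:kkm}
Let $I$ be a non-empty finite set, let $M>0$ and let $\Lambda=\{\lambda\in\RR_{\geq0}^I\mid\sum_i\lambda_i=M\}$. Let $(C_i)_{i\in I}$ be closed subsets of $\Lambda$. If every $\lambda\in\Lambda$ belongs to some $C_i$ with $\lambda_i>0$, then $\bigcap_{i\in I}C_i\neq\emptyset$.
\end{theorem}

\section{Colouring all but a spread set}\label{sec:spread}

This section is devoted to the following proposition.

\begin{proposition}\label{prop:spread}
There is an absolute constant $C_0\geq1$ with the following property. Let $n\geq2$ and $1\leq k\leq n$ be integers, and let $0<p\leq1$. Let $\Phi$ be a $p$-sparse random set of maps $V\to[k]$ with $\PP(\Phi\neq\emptyset)\geq n^{-4}$. Then $\mc Z_K$ is $(400n)^{-2}$-spread, where $K=C_0\,k\log(n)/p$.
\end{proposition}

We fix $n$, $k$, $p$ and $\Phi$ as in the statement. With $L$ from Theorem~\ref{thm:talagrand}, we set
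\[
t=\log(3n),\qquad B=\frac{16+64L}{p},\qquad C_0=57(16+64L).
\]
Note that $2<t\leq3\log n$, and so $19ktB\leq K$.

Mohar and Wu~\cite{MW16} order the vertices according to one weight function, and show that acyclic sets are sparse among the heavy vertices. The first lemma does this for a whole set of weight functions at once.

\begin{lemma}\label{lem:chaining}
Let $S\subseteq\RR_{\geq0}^V$ be a non-empty set such that $\|x\|_1\leq1/t$ for every $x\in S$, and $w(S)\leq4$. Then there is a map $\varphi:V\to[k]$ such that, for every $x\in S$,
\[
\sum_{uv\in E(G_\varphi)}\min(x_u,x_v)\leq B.
\]
\end{lemma}

\begin{proof}
Let $S_0,S_1,\dots$ be given by Theorem~\ref{thm:talagrand}, and set $s_j=\lfloor2^j/t\rfloor$. For $y\in S_j$, let $X_j(y)$ consist of the $\min(s_j,|V|)$ vertices on which $y$ is largest, with ties broken arbitrarily.

\begin{claim}\label{clm:phi}
There is $\varphi:V\to[k]$ such that $e_\varphi(X_j(y))<2^{j+2}/p$ for all $j\geq0$ and all $y\in S_j$.
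\end{claim}

\begin{proofclaim}
If $2^j<2t$, then $X_j(y)$ has at most one vertex and the inequality holds for every $\varphi$. For every $j$, we have $(3k)^{s_j}\leq2^{ts_j}\leq2^{2^j}$. As $\Phi$ is $p$-sparse, the probability that some $\varphi\in\Phi$ violates one of the inequalities is at most
\[
\sum_{j\,:\,2^j\geq2t}2^{2^j}\cdot2^{2^j}\cdot2^{-2^{j+2}}=\sum_{j\,:\,2^j\geq2t}4^{-2^j}\leq2\cdot4^{-2t}=2(3n)^{-4}.
\]
This is less than $\PP(\Phi\neq\emptyset)$, so a suitable $\varphi$ exists.
\end{proofclaim}

Let $x\in S$. For each $j$, choose $y^j\in S_j$ minimizing $\delta_j=\|x-y^j\|_\infty$, and write $X_j=X_j(y^j)$. Let $x^*_1\geq x^*_2\geq\dots$ be the coordinates of $x$ in non-increasing order, followed by zeros. Set $\theta_j=x^*_{s_j+1}+2\delta_j$.

If $v\notin X_j$, then each of the $s_j+1$ vertices $u\in X_j\cup\{v\}$ satisfies $y^j_u\geq y^j_v$, and thus $x_u\geq x_v-2\delta_j$. Hence $x_v\leq\theta_j$ for every $v\notin X_j$.

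We have $X_0=\emptyset$, and $X_j=V$ for large $j$. So for every edge $uv$, there is $j\geq0$ such that $\{u,v\}$ is included in $X_{j+1}$ but not in $X_j$, and then $\min(x_u,x_v)\leq\theta_j$. By Claim~\ref{clm:phi},
\begin{equation}\label{eq:chain}
\sum_{uv\in E(G_\varphi)}\min(x_u,x_v)\leq\sum_{j\geq0}\theta_j\,e_\varphi(X_{j+1})\leq\frac8p\Bigl(\sum_{j\geq0}2^jx^*_{s_j+1}+2\sum_{j\geq0}2^j\delta_j\Bigr).
\end{equation}
By the choice of the sets $S_j$, we have $\sum_j2^j\delta_j\leq4L$. To bound the other sum, let $N(r)$ be the number of vertices $v$ with $x_v>r$, for $r\geq0$. If $x^*_{s_j+1}>r$, then $s_j+1\leq N(r)$, and so $2^j<tN(r)$. Therefore
\[
\sum_{j\geq0}2^jx^*_{s_j+1}=\int_0^\infty\sum_{j\geq0}2^j\,\one[x^*_{s_j+1}>r]\,dr\leq\int_0^\infty2tN(r)\,dr=2t\|x\|_1\leq2.
\]
Thus the right-hand side of~\eqref{eq:chain} is at most $\frac8p(2+8L)=B$.
\end{proof}

The second lemma is the dual form of Proposition~\ref{prop:spread}. We will share each monochromatic edge between its two ends, and leave the overloaded vertices uncoloured.

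\begin{lemma}\label{lem:dual}
For every probability distribution $\pi$ on the non-empty subsets of $V$, there is $Z\in\mc Z_K$ such that
\[
\sum_{\emptyset\neq T\subseteq Z}\pi(T)\,e^{8t|T|}\leq1.
\]
\end{lemma}

\begin{proof}
Let $\mc T$ be the support of $\pi$. For $a\in\RR^V$, set
\[
F(a)=\ln\sum_{T\in\mc T}\pi(T)\,e^{a(T)-t|T|},\qquad \mu_a(T)=\pi(T)\,e^{a(T)-t|T|-F(a)},
\]
so that $\mu_a$ is a probability distribution on $\mc T$. For any probability distribution $\mu$ on $\mc T$, define $z^\mu\in\RR^V_{\geq0}$ and $J(\mu)$ by
\[
z^\mu_v=\sum_{T\ni v}\mu(T),\qquad J(\mu)=\sum_{T\in\mc T}\mu(T)\Bigl(t|T|+\ln\frac{\mu(T)}{\pi(T)}\Bigr).
\]
Recall that the relative entropy $\sum_T\mu(T)\ln\frac{\mu(T)}{\mu'(T)}$ of two distributions is non-negative. Taking $\mu'=\pi$ gives $J(\mu)\geq t\|z^\mu\|_1\geq1$. Taking $\mu'=\mu_a$ gives
\begin{equation}\label{eq:gibbs}
\langle z^\mu,a\rangle-J(\mu)\leq F(a),\qquad\text{with equality when }\mu=\mu_a.
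\end{equation}
Observe also that the gradient of $F$ at $a$ is $z^{\mu_a}$.

\begin{claim}\label{clm:allmu}
There is $\varphi:V\to[k]$ such that $\sum_{uv\in E(G_\varphi)}\min(z^\mu_u,z^\mu_v)\leq B\,J(\mu)$ for every $\mu$.
\end{claim}

\begin{proofclaim}
Let $S$ be the set of all vectors $z^\mu/J(\mu)$. Every $x\in S$ satisfies $\|x\|_1\leq1/t$. By~\eqref{eq:gibbs} with $a=\xi/2$, and since $J(\mu)\geq1$, the vector $x=z^\mu/J(\mu)$ satisfies
\[
\langle x,\xi\rangle\leq2+\frac{2F(\xi/2)}{J(\mu)}\leq2+2e^{F(\xi/2)}.
\]
Moreover $\EE\,e^{F(\xi/2)}=\sum_T\pi(T)\bigl(\frac43e^{-t}\bigr)^{|T|}\leq1$. Hence $w(S)\leq4$, and Lemma~\ref{lem:chaining} applies.
\end{proofclaim}

Call $d\in\RR^V_{\geq0}$ a \emph{load} if it is obtained as follows: each edge of $G_\varphi$ splits one unit into two non-negative shares, one for each end, and $d_v$ is the total received by $v$. Loads form a compact convex set. For $z\in\RR^V$, the minimum of $\langle z,d\rangle$ over all loads is $\sum_{uv\in E(G_\varphi)}\min(z_u,z_v)$.

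Choose a load $d$ minimizing $F(d/B)$, and set $\mu=\mu_{d/B}$. By the first-order optimality condition, $\langle z^\mu,d'-d\rangle\geq0$ for every load $d'$. So $d$ also minimizes $\langle z^\mu,\cdot\rangle$, and Claim~\ref{clm:allmu} gives $\langle z^\mu,d\rangle\leq B\,J(\mu)$. By the equality case of~\eqref{eq:gibbs},
\[
F(d/B)=\langle z^\mu,d\rangle/B-J(\mu)\leq0.
\]

Let $Z=\{v\in V\mid d_v>9tB\}$. If $T\subseteq Z$, then $d(T)/B-t|T|\geq8t|T|$. Hence
\[
\sum_{\emptyset\neq T\subseteq Z}\pi(T)\,e^{8t|T|}\leq e^{F(d/B)}\leq1.
\]
Every $X\subseteq V\setminus Z$ satisfies $e_\varphi(X)\leq d(X)\leq9tB|X|$. So every non-empty subgraph of $G_\varphi\setminus Z$ has a vertex of degree at most $18tB$, and $G_\varphi\setminus Z$ has a proper colouring $\psi$ with at most $19tB$ colours. The pair $(\varphi,\psi)$ is a proper colouring of $G\setminus Z$ with at most $19ktB\leq K$ colours, so $Z\in\mc Z_K$.
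\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spread}]
Consider the game in which one player picks $Z\in\mc Z_K$, the other picks a non-empty $T\subseteq V$, and the first pays $e^{8t|T|}\,\one[T\subseteq Z]$. By Lemma~\ref{lem:dual} and the minimax theorem, there is a random $Z\in\mc Z_K$ such that $\PP(T\subseteq Z)\leq e^{-8t|T|}$ for every $T$. Finally, $e^{-8t}\leq(3n)^{-8}\leq(400n)^{-2}$ because $n\geq2$.
\end{proof}

\section{Intersecting two spread sets}\label{sec:amplify}

We now prove Theorem~\ref{thm:amplify}. Graphs play no role in this section. The plan is to split $V$ at random into two halves, and to find a member of $\mc F$ that lies almost entirely in the first half, and another one that lies almost entirely in the second.

\subsection{Thinning}

We start with a form of Talagrand's thinning conjecture. That conjecture was proved by Fang and Wang~\cite{FW26} using a method of Li~\cite{L26}, and a related second moment argument appears in~\cite{PT26}. We give a short proof for the parameters we need.

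\begin{lemma}\label{lem:thinning}
Let $0<\alpha<1$ and let $Z$ be an $\alpha^2$-spread random subset of $V$. Let $W$ be independent of $Z$ and contain each element of $V$ independently with probability $\alpha$. Then $\EE f(Z\setminus W)\leq\EE f(W)$ for every non-decreasing function $f:2^V\to\RR$.
\end{lemma}

\begin{proof}
By considering the families $\{X\mid f(X)\leq r\}$, it suffices to show that $\PP(Z\setminus W\in\mc D)\geq\PP(W\in\mc D)$ for every non-empty family $\mc D$ closed under taking subsets. Set $\beta=\PP(W\in\mc D)>0$. Let
\[
Q(x)=\sum_{X\in\mc D}\ \prod_{v\in X}x_v\prod_{v\notin X}(1-x_v)=\sum_{T\subseteq V}c_T\prod_{v\in T}(x_v-\alpha),
\]
where the second equality defines the coefficients $c_T$. At the indicator vector of $W$, the polynomial $Q$ takes the value $\one[W\in\mc D]$. Computing the first two moments of this value gives
\[
c_\emptyset=\beta\qquad\text{and}\qquad\sum_Tc_T^2\bigl(\alpha(1-\alpha)\bigr)^{|T|}=\beta.
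\]

Define a random point $x\in\RR^V$ by
\[
x_v=\begin{cases}\alpha&\text{if }v\notin Z,\\ 1&\text{if }v\in Z\setminus W,\\ \alpha-(1-\alpha)^2/\alpha&\text{if }v\in Z\cap W.\end{cases}
\]
Given $Z$, the coordinates of $x$ are independent with mean $\alpha$. Their variance is $(1-\alpha)^3/\alpha$ on $Z$ and $0$ elsewhere. Hence $\EE\,Q(x)=\beta$ and
\[
\EE\,Q(x)^2=\sum_Tc_T^2\,\PP(T\subseteq Z)\Bigl(\frac{(1-\alpha)^3}{\alpha}\Bigr)^{|T|}\leq\beta.
\]
By the Cauchy--Schwarz inequality, $\PP(Q(x)\neq0)\geq\beta$. Now if $Z\setminus W\notin\mc D$, then every $X\in\mc D$ misses an element $v$ with $x_v=1$, and so $Q(x)=0$. Thus $\PP(Z\setminus W\in\mc D)\geq\beta$.
\end{proof}

\subsection{A log-concave coupling}

In Lemma~\ref{lem:thinning}, each element of $Z$ is lost with probability $\alpha$. The next lemma, which is the core of the paper, makes the loss exponentially small in $1/\alpha$. Two of its ingredients come from elsewhere. Couplings with log-concave conditional laws were used by Hua, Song and Tudose~\cite{HST26} for Gaussian vectors. Bounding the measure of a shifted orthant through densities on the boundary is an idea of Bobkov and Nazarov~\cite{BN03}. We use a fixed point argument to make all these densities large at the same time.

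\begin{lemma}\label{lem:coupling}
Let $0<\alpha<1$, let $\mc F$ be an $\alpha^2$-spread family, and let $\omega$ be uniform on $[0,1]^V$. There is a random member $Z$ of $\mc F$, defined jointly with $\omega$, such that the set $\{v\in Z\mid\omega_v\geq\frac12\}$ is $e^{-1/(12\alpha)}$-spread.
\end{lemma}

\begin{proof}
We may assume that $\emptyset\notin\mc F$. Let $Z_0$ be an $\alpha^2$-spread random member of $\mc F$, independent of $\omega$. After discarding some members of $\mc F$, we may assume that $\rho=\min_{A\in\mc F}\PP(Z_0=A)$ is positive. Set
\[
I=\{(A,v)\mid A\in\mc F,\ v\in A\},\qquad M=1+\frac{\ln|\mc F|}{\alpha\rho},
\]
and let $\Lambda$ be the simplex of Theorem~\ref{thm:kkm}. Given $\lambda\in\Lambda$, we define the following functions of $\omega$, for $A\in\mc F$:
\[
\ell_A=\sum_{v\in A}\lambda_{A,v}(3\alpha-\omega_v),\qquad\Psi=\ln\sum_{A\in\mc F}e^{\ell_A},\qquad q_A=e^{\ell_A-\Psi}.
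\]
Each $\ell_A$ is affine, so $\Psi$ is convex and each $q_A$ is positive and log-concave. Moreover $\sum_Aq_A=1$. For a well chosen $\lambda$, we will take $Z=A$ with probability $q_A(\omega)$.

\begin{claim}\label{clm:average}
For every $\lambda\in\Lambda$, we have $\EE\sum_Aq_A\ell_A\geq0$.
\end{claim}

\begin{proofclaim}
Let $W=\{v\mid\omega_v\leq\alpha\}$. The function
\[
f(X)=\max_{A\in\mc F}\ \sum_{v\in A}\lambda_{A,v}\bigl(2\alpha-\one[v\notin X]\bigr)
\]
is non-decreasing. Since $\omega_v\leq\alpha+\one[v\notin W]$, we have $\Psi\geq\max_A\ell_A\geq f(W)$. We apply Lemma~\ref{lem:thinning} and then take $A=Z_0$ in the maximum:
\[
\EE\,\Psi\geq\EE f(Z_0\setminus W)\geq\EE\sum_{v\in Z_0}\lambda_{Z_0,v}\bigl(2\alpha-\one[v\in W]\bigr)=\alpha\,\EE\sum_{v\in Z_0}\lambda_{Z_0,v}\geq\alpha\rho M\geq\ln|\mc F|.
\]
The claim follows, as $\sum_Aq_A\ell_A=\Psi+\sum_Aq_A\ln q_A\geq\Psi-\ln|\mc F|$.
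\end{proofclaim}

Let $\omega^v$ be obtained from $\omega$ by setting the coordinate $v$ to $0$. For $(A,v)\in I$, set
\[
a_A=\EE\,q_A(\omega)\qquad\text{and}\qquad b_{A,v}=\EE\,q_A(\omega^v).
\]
These numbers depend continuously on $\lambda$.

\begin{claim}\label{clm:fixed}
There is $\lambda\in\Lambda$ such that $b_{A,v}\geq a_A/(6\alpha)$ for every $(A,v)\in I$.
\end{claim}

\begin{proofclaim}
Consider any $\lambda\in\Lambda$. For $v\in V$, set
\[
g_v=\sum_{A\ni v}\lambda_{A,v}\,q_A=-\frac{\partial\Psi}{\partial\omega_v}.
\]
As $\Psi$ is convex, we have $0\leq g_v(\omega)\leq g_v(\omega^v)$. Claim~\ref{clm:average} states that $\sum_v\EE[g_v(\omega)(3\alpha-\omega_v)]\geq0$. Since $\omega^v$ and $\omega_v$ are independent, we get
\begin{align*}
3\alpha\sum_v\EE\,g_v(\omega)&\leq\sum_v\EE\bigl[g_v(\omega)(6\alpha-\omega_v)\bigr]\\
&\leq\sum_v\EE\bigl[g_v(\omega^v)\max(6\alpha-\omega_v,0)\bigr]\leq18\alpha^2\sum_v\EE\,g_v(\omega^v).
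\end{align*}
In other words,
\[
\sum_{(A,v)\in I}\lambda_{A,v}\Bigl(b_{A,v}-\frac{a_A}{6\alpha}\Bigr)\geq0.
\]
Hence some $(A,v)\in I$ satisfies both $\lambda_{A,v}>0$ and $b_{A,v}\geq a_A/(6\alpha)$. We conclude by applying Theorem~\ref{thm:kkm} to the closed sets $C_{A,v}=\{\lambda\in\Lambda\mid b_{A,v}\geq a_A/(6\alpha)\}$.
\end{proofclaim}

Fix $\lambda$ as in Claim~\ref{clm:fixed} and, given $\omega$, let $Z=A$ with probability $q_A(\omega)$. Let $T\subseteq A\in\mc F$. For a real $s$, set
\[
u(s)=\PP(Z=A\text{ and }\omega_v\geq s\text{ for all }v\in T)=\int_{[0,1]^V}q_A(x)\prod_{v\in T}\one[x_v\geq s]\,dx.
\]
The pairs $(s,x)$ with $x\in[0,1]^V$ and $x_v\geq s$ for all $v\in T$ form a convex set, and $q_A$ is log-concave. So $u$ is log-concave by Theorem~\ref{thm:prekopa}. We have $u(0)=a_A>0$. Since $q_A$ is continuous, and the points of the cube with two coordinates below $s$ have volume $O(s^2)$, the right derivative of $u$ at $0$ is $-\sum_{v\in T}b_{A,v}$. As $\ln u$ lies below its tangent at $0$, we obtain
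\[
u(1/2)\leq a_A\exp\Bigl(-\frac12\sum_{v\in T}\frac{b_{A,v}}{a_A}\Bigr)\leq a_A\,e^{-|T|/(12\alpha)}.
\]
The lemma follows by summing over all $A\in\mc F$ containing $T$, since $\sum_Aa_A=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:amplify}}

Set $\alpha=\sqrt\eps$. The point $(1-\omega_v)_{v\in V}$ is also uniform on $[0,1]^V$. Applying Lemma~\ref{lem:coupling} to $\omega$ and to this point, we get random members $Z$ and $Z'$ of $\mc F$ such that
\[
Y=\{v\in Z\mid\omega_v\geq\tfrac12\}\qquad\text{and}\qquad Y'=\{v\in Z'\mid\omega_v\leq\tfrac12\}
\]
are both $e^{-1/(12\alpha)}$-spread. If $T\subseteq Z\cap Z'$, then $T$ splits into a subset of $Y$ and a subset of $Y'$. There are $2^{|T|}$ ways to split $T$, and in each of them one part has at least $|T|/2$ elements. Hence
\[
\PP(T\subseteq Z\cap Z')\leq2^{|T|}e^{-|T|/(24\alpha)},
\]
as required. \qed

\medskip

The following form is convenient to iterate.

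\begin{corollary}\label{cor:iterate}
Let $y\geq1$. If $\mc F$ is $(400y)^{-2}$-spread, then $\mc F\wedge\mc F$ is $(400\cdot2^y)^{-2}$-spread.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:amplify}, it is enough to check that $2e^{-50y/3}\leq400^{-2}\,4^{-y}$. This holds because $(\frac{50}{3}-\ln4)\,y>15>\ln(2\cdot400^2)$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:subgraph}}\label{sec:end}

It remains to merge many partial colourings into a colouring of the whole graph. We use the Lipschitz percolation argument of Dirr, Dondl, Grimmett, Holroyd and Scheutzow~\cite{DDGHS10}.

\begin{lemma}\label{lem:merge}
If $\mc Z_K$ is $\eps$-spread and $\eps(\Delta(G)+1)^2<1$, then $\chi(G)\leq2K$.
\end{lemma}

\begin{proof}
Write $\Delta=\Delta(G)$, and let $Z_0,Z_1,\dots$ be independent $\eps$-spread random members of $\mc Z_K$. We define a digraph on $V\times\{0,1,2,\dots\}$, in which $V\times\{i\}$ is called \emph{level $i$}. It has two kinds of arcs:
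\begin{itemize}
\item an \emph{upward arc} from $(v,i)$ to $(v,i+1)$ whenever $v\in Z_i$;
\item a \emph{downward arc} from $(v,i)$ to $(u,i-1)$ whenever $uv\in E(G)$ and $i\geq1$.
\end{itemize}
A dipath from level $0$ to level $r$ with $a$ upward arcs has $a-r$ downward arcs. So $a\geq r$, and there are at most $|V|(\Delta+1)^{2a}$ sequences of distinct vertices that could form such a dipath. Each of them does so with probability at most $\eps^a$, because the $Z_i$ are independent and $\eps$-spread. Hence level $r$ is reachable from level $0$ with probability at most
\[
|V|\sum_{a\geq r}\bigl(\eps(\Delta+1)^2\bigr)^a,
\]
which is less than $1$ for large $r$. We may thus fix $Z_0,Z_1,\dots$ so that only finitely many levels are reachable from level $0$.

For $v\in V$, let $\tau(v)$ be the largest $i\geq0$ such that $(v,i)$ is reachable from level $0$. By maximality, $v\notin Z_{\tau(v)}$. Because of the downward arcs, $|\tau(u)-\tau(v)|\leq1$ for every edge $uv$. For each $i$, let $\psi_i$ be a proper colouring of $G\setminus Z_i$ with colours $1,\dots,\lfloor K\rfloor$. Give $v$ the colour
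\[
\bigl(\psi_{\tau(v)}(v),\ \tau(v)\bmod2\bigr).
\]
If two adjacent vertices agree on the second coordinate, then they have the same value of $\tau$, and so they differ on the first. This is a proper colouring of $G$ with at most $2K$ colours.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:subgraph}]
For Theorem~\ref{thm:main}, set $p=\frac12$. In both cases, set
\[
k=\Bigl\lfloor\frac{p\,\chi}{2^{h+2}\,C_0\log\chi}\Bigr\rfloor.
\]
It suffices to show that $\dic(D)>k$ (resp.\ $\chi(G_p)>k$) with probability at least $1-\chi^{-4}$. Both theorems then hold with $c=1/(8C_0)$. This is clear if $k=0$, so we may assume that $1\leq k\leq\chi$.

Let $\Phi$ be the set of $k$-dicolourings of $D$ (resp.\ of proper $k$-colourings of $G_p$). It is $p$-sparse by Lemma~\ref{lem:count}. Assume for contradiction that $\PP(\Phi\neq\emptyset)>\chi^{-4}$. By Proposition~\ref{prop:spread} with $n=\chi$, the family $\mc Z_K$ is $(400\chi)^{-2}$-spread, where
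\[
K=C_0\,k\log(\chi)/p\leq\chi/2^{h+2}.
\]
Applying Corollary~\ref{cor:iterate} and~\eqref{eq:double} $h$ times, we find that $\mc Z_{2^hK}$ is $(400\tow_h(\chi))^{-2}$-spread. Since $\Delta(G)+1\leq2\tow_h(\chi)$, Lemma~\ref{lem:merge} gives $\chi\leq2^{h+1}K\leq\chi/2$, a contradiction.
\end{proof}

\section{Perspectives}\label{sec:perspectives}

The factor $2^h$ comes only from the repeated use of Theorem~\ref{thm:amplify}. It is therefore natural to ask how many members of a spread family are needed to get an empty intersection. The answer is not bounded. The construction below iterates the intersecting spread families of~\cite{LSZ19,ALWZ21}.

\begin{proposition}\label{prop:limit}
Every $\frac12$-spread family on $N$ points has at most $18\cdot2^{\log^*N}$ members whose intersection is empty. On the other hand, for every $q\geq1$, there is a $\frac12$-spread family on $N$ points, with $\log^*N\leq2q+1$, in which any $q$ members have a common point.
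\end{proposition}

\begin{proof}
The intersection of $18$ independent $\frac12$-spread sets is $400^{-2}$-spread. After $\log^*N$ applications of Corollary~\ref{cor:iterate}, we get a $(400N)^{-2}$-spread random set. Its expected size is less than $1$, so it is sometimes empty. This proves the first statement.

For the second, we build an $\eps_q$-spread family $\mc F_q$ on $N_q$ points, where $\eps_q=\frac16\prod_{i=1}^{q-1}(1+2^{-i})<\frac12$. Let $\mc F_1$ consist of the singletons of a set of $6$ points. Given $\mc F_q$, take $m=2^q6^{N_q}$ disjoint copies of its ground set. A member of $\mc F_{q+1}$ consists of one entire copy, together with a member of $\mc F_q$ in each other copy. By induction, any $q+1$ members have a common point in the copy that the first of them contains entirely.

Choose the entire copy uniformly, and the other parts independently and $\eps_q$-spread. If $T$ has $t_i$ points in the $i$-th copy, then it is included in the resulting set with probability at most
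\[
\frac1m\sum_{i=1}^m\eps_q^{|T|-t_i}\leq\eps_q^{|T|}\Bigl(1+\frac{|T|\,6^{N_q}}{m}\Bigr)\leq\eps_{q+1}^{|T|}.
\]
Finally, $\log^*N_1=3$ and $N_{q+1}=mN_q\leq\tow_2(N_q)$.
\end{proof}

We expect the construction to be closer to the truth.

\begin{conjecture}
Every $\frac12$-spread family on $N\geq2$ points has $O(\log^*N)$ members whose intersection is empty.
\end{conjecture}

Together with Proposition~\ref{prop:spread}, this would replace $2^{\log^*\Delta(G)}$ by $\log^*|V(G)|$ in Corollary~\ref{cor:main}. Proposition~\ref{prop:limit} shows that no statement about general spread families can remove the factor altogether. A proof of Conjecture~\ref{conj:ENL} along these lines would have to use more of the structure of the families $\mc Z_K$, or more about orientations than Lemma~\ref{lem:count}.

\end{document}
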